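# Every growth rate occurs: special groups and Kleinian limit sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a compact special cube complex has subgroups of every exponential growth rate between zero and its own, and that the growth rates of finitely generated subgroups are dense. The same holds for every cubulated hyperbolic group with any word metric. This answers a question of Coulon, Louvaris, Wise and Yehuda. We deduce that, for every $n\ge2$, every number in $[0,n-1]$ is the Hausdorff dimension of the limit set of a convex cocompact group acting on $\mathbb H^n$. We also construct hyperbolic groups whose growth spectra have arbitrarily many gaps.

## 1. Introduction

Let a group $G$ act properly by isometries on a metric space $X$ with base point $o$, and write $|g|=d(o,go)$. The *growth rate* of a subgroup $H$ is
$$\omega(H)=\limsup_{r\to\infty}\frac1r\log\#\{h\in H:|h|\le r\}.$$
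It is the critical exponent of the series $P_H(s)=\sum_{h\in H}e^{-s|h|}$. It is unchanged by moving $o$, conjugating $H$, or passing to a subgroup of finite index. For a convex cocompact group of isometries of $\mathbb H^n$, it equals the Hausdorff dimension of the limit set [Su1].

The *growth spectrum* is
$$\operatorname{Spec}(G,X)=\{\omega(H):H\le G\}\subset[0,\omega(G)].$$
It is the analogue for groups of the dimension spectrum of an iterated function system.

### Previous results

- Quaternionic hyperbolic lattices have a gap at the top of the spectrum (Corlette [Co]). So do all hyperbolic groups with property (T) [CDS].
- Fundamental groups of compact special cube complexes have infinite-index quasiconvex subgroups whose growth rates tend to $\omega(G)$ (Li–Wise [LW]).
- A free group with a free basis has full spectrum (Louvaris–Wise–Yehuda [LWY]; see also [Ti]).
- The strongest general results are due to Coulon, Louvaris, Wise and Yehuda [CLWY]. Convex cocompact actions of free and surface groups have full spectrum. For any proper action on a proper geodesic hyperbolic space, the spectrum contains an interval $[0,\omega_{\mathcal F}]$ with $\omega_{\mathcal F}\ge\omega(G)/2$, and the rates of convex cocompact free subgroups are dense in that interval.
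- For lattices acting on $\mathbb H^n$ with $n\le3$, the rates of convex cocompact free subgroups are dense in $[0,n-1]$ (Bowen [Bo1]). For even $n\ge4$, the rates of discrete free groups are bounded away from $n-1$ [Bo2]. So free subgroups cannot give the whole spectrum in general.

The authors of [CLWY] say that *growth density* holds if the rates of finitely generated subgroups are dense in $[0,\omega(G)]$. They ask:

1. Does growth density hold for the fundamental group of a compact special cube complex, when that group is non-elementary (relatively) hyperbolic?
2. Does it hold for fundamental groups of hyperbolic $n$-manifolds, $n\ge3$?
3. Are there groups with several gaps in their growth spectrum?

### New results

Call $(G,Y)$ a *special pair* if $G$ acts freely on a CAT(0) cube complex $Y$ and the quotient is compact and special in the sense of Haglund–Wise [HW1]. An action of a finitely generated group on a hyperbolic space is *convex cocompact* if the orbit map is a quasi-isometric embedding.

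**Theorem A.** *Let $(G,Y)$ be a special pair, and let $G$ act on $X$ in one of the following ways.*

- *(a) $X=Y$, with the combinatorial metric.*
- *(b) $X$ is a proper geodesic hyperbolic space and the action is convex cocompact.*
- *(c) $X=\mathbb H^n$ and $G$ is a non-uniform lattice.*

*Then $\operatorname{Spec}(G,X)=[0,\omega(G)]$, and the growth rates of finitely generated undistorted subgroups are dense in this interval.*

Case (a) answers Question 1, with no hyperbolicity assumption. Both conclusions pass to groups containing $G$ with finite index. The theorem therefore covers:

- right-angled Artin and Coxeter groups with their standard word metrics;
- by Agol's theorem [Ag], every hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex, with any word metric;
- uniform arithmetic lattices of simple type acting on $\mathbb H^n$, which exist for every $n\ge2$ and are virtually compact special [HW2].

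It answers Question 2 for all finite-volume manifolds with virtually compact special fundamental group. We do not treat other lattices, or arbitrary word metrics on non-hyperbolic groups.

**Theorem B.** *For every $n\ge2$ and every $s\in[0,n-1]$, there is a torsion-free convex cocompact subgroup of $\operatorname{Isom}^+(\mathbb H^n)$ whose limit set has Hausdorff dimension exactly $s$.*

This was known for $n\le3$; see [Bo1, §1.2]. For $n\ge4$, classical Schottky groups give an interval of dimensions bounded away from $n-1$ [PS], and a construction of McMullen gives dimensions accumulating at $n-1$ (see [Ma]). To our knowledge, even density in $[0,n-1]$ was not known for $n\ge4$.

The last result answers Question 3.

**Theorem C.** *For every $m\ge2$ there is a torsion-free hyperbolic group without property (T), acting properly and cocompactly on a geodesic hyperbolic space, such that the closure of its growth spectrum has at least $m$ gaps.*

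### Method

We start from an idea of Das and Simmons [DS]. They show that adding one map with derivative $D$ to a conformal iterated function system of dimension $\delta$ raises the dimension by $\Theta(D^\delta)$. They test the perturbed transfer operator on a positive function, then convert the change in spectral radius into a change in dimension. When this one-step estimate is uniform over subsystems, it controls the whole spectrum.

They use this to produce thin spectra. We use it to produce full ones, with an orbit of hyperplanes in place of the added map. Proposition 1 converts growth rates into operator norms, uniformly over all subgroups. Lemma 3 shows that one widely spaced family of hyperplanes changes the norm very little. Sections 6 and 7 use the $O(D^s)$ cost of a new generator directly.

Several other ideas are borrowed. Proposition 1 is a coarse form of the Grigorchuk–Cohen cogrowth formula, and its median count comes from proofs of rapid decay [CR]. Lemma 3 is a version of IMS localization from spectral theory. Taking many small steps in a large finite cover, and passing from density to exact values by ping-pong, both appear for free groups in [CLWY].

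## 2. Preliminaries

We identify a CAT(0) cube complex with its vertex set. The distance between two vertices is the number of hyperplanes separating them. The *carrier* of a hyperplane is the set of endpoints of its dual edges.

A nonempty convex set $C$ has a 1-Lipschitz *gate map* $\pi_C:Y\to C$, which satisfies
$$d(x,y)=d(x,\pi_Cx)+d(\pi_Cx,y)\qquad(y\in C).\tag{1}$$
A hyperplane that separates $\pi_Cx$ from $\pi_Cx'$ also separates $x$ from $x'$.

Let $(G,Y)$ be a special pair. Call $H\le G$ *convex* if it acts cocompactly on a nonempty convex subcomplex $C$. Then $H$ is finitely generated and undistorted, and $(H,C)$ is again a special pair. The group $G$ is torsion-free and residually finite. Its hyperplane stabilizers are separable, that is, they are intersections of finite-index subgroups. See [HW1] for these facts.

We use the following observation twice.

**(P)** If a group acts cocompactly on $Y$ and preserves a partition of $Y$, then the stabilizer of each part acts cocompactly on that part.

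Indeed, an element that takes one vertex of a part to another vertex of the same part stabilizes the part.

We write $H_D$ for the stabilizer of a set $D$ in $H$, and
$$(x|y)=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big).$$

## 3. Growth rates as operator norms

In this section $G$ acts as in (a) or (b). Specialness is not used.

For $x,y\in G$ put $d(x,y)=|x^{-1}y|$, and let $B_r=\{g\in G:|g|\le r\}$. There are a constant $c>0$ and a polynomial $p$ such that, with
$$I(x,y)=\{z\in G:d(x,z)+d(z,y)\le d(x,y)+c\},$$
the following hold.

- **(M1)** $B_{k(r-c)}\subset (B_r)^k$ for all $r>c$ and $k\ge1$.
- **(M2)** $I(x,y)\cap I(y,z)\cap I(x,z)\neq\emptyset$ for all $x,y,z$.
- **(M3)** $\#\{z\in I(x,y):d(x,z)\le r\}\le p(r)$ for all $x,y$ and $r\ge 0$.

To check these, note that geodesics between orbit points stay within bounded distance of the orbit. Subdividing such a geodesic gives (M1). For (M2), take an orbit point near the median in case (a), or near the centre of a thin triangle in case (b).

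For (M3), let $z\in I(x,y)$. In case (b), $zo$ is within bounded distance of a fixed geodesic $[xo,yo]$. In case (a), it is within $c/2$ of the combinatorial interval between $xo$ and $yo$, and this interval embeds isometrically in $\mathbb Z^{\dim Y}$ [BCGNW]. A ball of bounded radius contains $go$ for only boundedly many $g$, so (M3) follows.

For $H\le G$, define an operator on $\ell^2(H\backslash G)$ by
$$T_rf(Hx)=\sum_{g\in B_r}f(Hxg),$$
and let $\rho_r(H)$ be its norm. Its matrix is symmetric and nonnegative. Put
$$\omega^*(H)=\max\{\omega(H),\ \omega(G)/2\}.$$

**Proposition 1.** *As $r\to\infty$, $\frac1r\log\rho_r(H)$ converges to $\omega^*(H)$, uniformly over all subgroups $H\le G$.*

*Proof. Lower bound.* Let $\delta$ be the indicator function of the coset $H$. By (M1),
$$\#(H\cap B_{k(r-c)})\le\langle T_r^k\delta,\delta\rangle\le\rho_r(H)^k.$$
Hence $\rho_r(H)\ge e^{(r-c)\omega(H)}$. Taking $H=G$ gives $\#B_r\ge e^{(r-c)\omega(G)}$, so in particular $\omega(G)<\infty$.

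The function $T_r\delta$ has nonnegative integer values with sum $\#B_r$. Thus $\rho_r(H)^2\ge\|T_r\delta\|^2\ge\#B_r$. Together these bounds give
$$\rho_r(H)\ge e^{(r-c)\omega^*(H)}.\tag{2}$$

*Upper bound.* Fix $s>\omega^*(H)$ and $x\in G$. For each $y\in xB_r$, choose $z\in I(x,1)\cap I(x,y)\cap I(1,y)$ and put $u=z^{-1}y$. Then $d(x,z)+|u|\le r+c$, so
$$|y|\ge|z|+|u|-c\ge|x|-d(x,z)+|u|-c\ge|x|+2|u|-r-2c.$$
The pair $(z,u)$ determines $y$. By (M3), there are at most $p(r+c)$ choices of $z$. Since $2s>\omega(G)$, we obtain
$$\sum_{y\in xB_r}e^{-s|y|}\le Q(r)\,e^{s(r+2c)}\,e^{-s|x|},\qquad Q(r):=p(r+c)\sum_{u\in B_{r+c}}e^{-\omega(G)|u|}.\tag{3}$$
For every $\eta>0$, the last sum is at most $e^{\eta(r+c)}P_G(\omega(G)+\eta)$. Hence $\log Q(r)=o(r)$, and $Q$ does not depend on $H$.

The function $\Phi(Hx)=\sum_{h\in H}e^{-s|hx|}$ is positive, and it is finite because $s>\omega(H)$. Summing (3) over a coset gives
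$$T_r\Phi\le Q(r)e^{s(r+2c)}\Phi.$$
By the Schur test, $\rho_r(H)\le Q(r)e^{s(r+2c)}$. Now let $s\downarrow\omega^*(H)$ and combine with (2). Since $\omega^*(H)\le\omega(G)$, the error is uniform in $H$. ∎

## 4. The effect of one cut

Call a partition $\mathcal V$ of a metric space *$R$-sparse* if every ball of radius $R$ meets at most two parts.

**Lemma 2.** *Let $H$ act isometrically on a metric space $C$, preserving an $R$-sparse partition $\mathcal V$. There is an $H$-equivariant map $y\mapsto\xi_y$ from $C$ to the nonnegative, finitely supported unit vectors of $\ell^2(\mathcal V)$ such that $\|\xi_y-\xi_z\|\le2d(y,z)/R$.*

*Proof.* For $D\in\mathcal V$, put $\eta_y(D)=\max\{0,R-d(y,D)\}$. This vector has at most two nonzero coordinates, and its norm is at least $R$. Each coordinate is 1-Lipschitz in $y$, so $\|\eta_y-\eta_z\|\le2d(y,z)$.

Set $\xi_y=\eta_y/\|\eta_y\|$. Then $R\xi_y$ is the nearest-point projection of $\eta_y$ to the closed ball of radius $R$ in $\ell^2(\mathcal V)$, and this projection is 1-Lipschitz. ∎

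**Lemma 3.** *In Lemma 2, suppose that $H\le G$. Let $\phi:G\to C$ be an $H$-equivariant map with $d(\phi(x),\phi(xg))\le\ell$ for all $x\in G$ and $g\in B_r$. If $R>2\ell$, then*
$$\sup_{D\in\mathcal V}\rho_r(H_D)\ \ge\ \Big(1-\frac{2\ell^2}{R^2}\Big)\rho_r(H).$$

*Proof.* Let $\Omega=H\backslash(G\times\mathcal V)$, where $H$ acts diagonally. The group $G$ acts on $\Omega$ by right multiplication in the first coordinate. As a $G$-set, $\Omega$ is the disjoint union of the sets $H_D\backslash G$, where $D$ runs over representatives of $H\backslash\mathcal V$. So the norm of $T_r$ on $\ell^2(\Omega)$ is $\sup_D\rho_r(H_D)$.

Let $f\ge0$ be a finitely supported unit vector in $\ell^2(H\backslash G)$. Define
$$F[x,D]=f(Hx)\,\xi_{\phi(x)}(D).$$
This is well defined by equivariance. Since $H$ acts freely on $G$, a sum over $\Omega$ is a sum over coset representatives $x$ and all $D\in\mathcal V$. Hence $\|F\|=1$ and
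$$\langle T_rF,F\rangle=\sum_{Hx}\sum_{g\in B_r}f(Hx)f(Hxg)\,\langle\xi_{\phi(x)},\xi_{\phi(xg)}\rangle\ \ge\ \Big(1-\frac{2\ell^2}{R^2}\Big)\langle T_rf,f\rangle.$$
Here we used $\langle\xi,\xi'\rangle=1-\frac12\|\xi-\xi'\|^2$ for unit vectors. Because $T_r$ has a symmetric nonnegative matrix, the supremum of $\langle T_rf,f\rangle$ over such $f$ is $\rho_r(H)$. ∎

Specialness provides a complete sequence of sparse cuts.

**Lemma 4.** *Let $(G,Y)$ be a special pair and let $R>0$. There are a finite-index subgroup $N\le G$ and successively finer $N$-invariant partitions $\mathcal P_0,\dots,\mathcal P_k$ of $Y$ into convex sets such that:*

1. *$\mathcal P_0=\{Y\}$, and $\mathcal P_k$ is the partition into single vertices;*
2. *$\mathcal P_i$ induces an $R$-sparse partition of each $C\in\mathcal P_{i-1}$;*
3. *$N_C$ is a convex subgroup for every part $C$ of every $\mathcal P_i$.*

*Proof.* Let $\Sigma$ be a hyperplane, with carrier $A$ and stabilizer $S$. The group $S$ acts cocompactly on $A$, so
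$$E=\{g\in G:d(A,gA)\le2R\}$$
is a finite union of double cosets $SgS$. By separability, some finite-index subgroup $G_\Sigma\supset S$ omits a representative of each of these double cosets other than $S$. Then $G_\Sigma\cap E=S$.

Do this for one hyperplane in each of the finitely many $G$-orbits. Let $N$ be a finite-index normal subgroup contained in all the resulting groups $G_\Sigma$. By normality, distinct hyperplanes in any one $N$-orbit have carriers more than $2R$ apart.

List the $N$-orbits of hyperplanes as $\mathcal W_1,\dots,\mathcal W_k$. Put two vertices in the same part of $\mathcal P_i$ if no hyperplane of $\mathcal W_1\cup\dots\cup\mathcal W_i$ separates them. The parts are intersections of half-spaces, so they are convex. Statement 1 is clear, and statement 3 follows from (P).

For statement 2, consider a ball of radius $R$. A hyperplane that separates two of its points separates one of them from the centre, so its carrier meets the ball. At most one member of $\mathcal W_i$ can do this. ∎

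## 5. Density

**Proposition 5.** *In cases (a) and (b), the growth rates of convex subgroups are dense in $[0,\omega(G)]$.*

*Proof.* Assume $\omega(G)>0$, and fix $\varepsilon>0$ and $y_0\in Y$. Make the following choices in order.

- Choose $r$ so that the error in Proposition 1 is at most $\varepsilon/3$.
- Put $\ell=\max_{g\in B_r}d_Y(y_0,gy_0)$.
- Choose $R>2\ell$ with $1-2\ell^2/R^2\ge e^{-r\varepsilon/3}$.
- Take $N$ and the partitions $\mathcal P_i$ from Lemma 4.

Given $C\in\mathcal P_{i-1}$, apply Lemma 3 with $H=N_C$, the partition of $C$ induced by $\mathcal P_i$, and $\phi(x)=\pi_C(xy_0)$. There are finitely many $N_C$-orbits of parts, so the supremum is attained at some part $D\subset C$. Its stabilizer in $N_C$ is $N_D$. By Proposition 1,
$$0\le\omega^*(N_C)-\omega^*(N_D)\le\varepsilon.$$

Starting from $C=Y$, we obtain a chain of convex subgroups from $N$ to the trivial group. Along the chain, $\omega^*$ falls from $\omega(G)$ to $\omega(G)/2$ in steps of size at most $\varepsilon$.

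Let $\mathcal S$ be the set of growth rates of convex subgroups. Every value of $\omega^*$ above $\omega(G)/2$ along the chain belongs to $\mathcal S$. Since $\varepsilon$ is arbitrary,
$$[\omega(G)/2,\ \omega(G)]\subset\overline{\mathcal S}.$$

Each convex subgroup $H$, acting cocompactly on a convex set $C$, satisfies the same hypotheses as $G$. In case (a), $C$ is isometrically embedded in $Y$. In case (b), $H$ is undistorted, so it acts convex cocompactly on $X$. Moreover, convex subgroups for $(H,C)$ are convex for $(G,Y)$.

Hence $[t/2,t]\subset\overline{\mathcal S}$ for every $t\in\mathcal S$. By induction, $[2^{-j}\omega(G),\omega(G)]\subset\overline{\mathcal S}$ for all $j$. ∎

For non-uniform lattices we run the same argument with the Laplacian in place of $T_r$.

**Proposition 6.** *In case (c), the growth rates of finitely generated undistorted subgroups are dense in $[0,n-1]$.*

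*Proof.* Here $\omega(G)=n-1$. By the result of [CLWY, Theorem B] recalled in Section 1, convex cocompact free subgroups give density in $[0,(n-1)/2]$. Such subgroups are undistorted. It remains to treat the upper half of the interval.

Let $\lambda(H)$ be the infimum of $\|\nabla f\|_2^2/\|f\|_2^2$ over nonzero $f\in C_c^\infty(H\backslash\mathbb H^n)$. The Elstrodt–Patterson–Sullivan formula [Su2] states that
$$\lambda(H)=\omega^*(H)\big(n-1-\omega^*(H)\big),\qquad\omega^*(H)=\max\{\omega(H),(n-1)/2\}.$$
Fix $\varepsilon>0$. It suffices to prove the following for $R$ large in Lemma 4: each $C\in\mathcal P_{i-1}$ contains a part $D\in\mathcal P_i$ with $\lambda(N_D)\le\lambda(N_C)+2\varepsilon$. This gives a chain of convex subgroups along which $\lambda$ rises from $0$ to $(n-1)^2/4$ in steps of size at most $2\varepsilon$.

Fix a $G$-invariant family of disjoint open horoballs with cocompact complement. Choose a smooth $G$-invariant function $\theta:\mathbb H^n\to[0,\pi/2]$ that is supported in the horoballs, equals $\pi/2$ outside a cocompact set, and satisfies $|\nabla\theta|^2\le\varepsilon$. A slowly increasing function of the depth in the horoballs will do. Choose $0\le\psi\in C_c^\infty(\mathbb H^n)$ with $\sum_{g\in G}\psi(g^{-1}z)=1$ on an invariant open neighbourhood $U$ of $\operatorname{supp}(\cos\theta)$. These choices are made before $R$.

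Let $H=N_C$, and take $\mathcal V$, $\xi$ and $\phi$ as in the previous proof. For $z\in U$, put
$$v(z)=\sum_{g\in G}\psi(g^{-1}z)\,\xi_{\phi(g)}.$$
This map is $H$-equivariant. If $z$ lies in both $g\operatorname{supp}\psi$ and $g'\operatorname{supp}\psi$, then $g^{-1}g'$ belongs to a fixed finite set. Hence $\|\xi_{\phi(g)}-\xi_{\phi(g')}\|=O(1/R)$.

The coefficients in $v$ sum to $1$, and their gradients sum to $0$. Therefore $\|v\|=1+O(1/R)$ and $\|\nabla v\|=O(1/R)$, with constants independent of $N$ and $C$. For large $R$, the unit vector $\zeta=v/\|v\|$ satisfies $\|\nabla\zeta\|^2\le\varepsilon$.

The unit vector $\Xi=(\sin\theta,\ \zeta\cos\theta)\in\mathbb R\oplus\ell^2(\mathcal V)$ then satisfies $\|\nabla\Xi\|^2\le2\varepsilon$. For $f\in C_c^\infty(H\backslash\mathbb H^n)$ we have, pointwise,
$$\|\nabla(f\Xi)\|^2=|\nabla f|^2+f^2\|\nabla\Xi\|^2.$$
Define $u_\infty=f\sin\theta$ on $H\backslash\mathbb H^n$. For each representative $D$ of $H\backslash\mathcal V$, define $u_D=f\,\zeta(D)\cos\theta$ on $H_D\backslash\mathbb H^n$. All these functions have compact support. Integrating and unfolding gives
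$$\sum_\alpha\|u_\alpha\|_2^2=\|f\|_2^2,\qquad\sum_\alpha\|\nabla u_\alpha\|_2^2\le\|\nabla f\|_2^2+2\varepsilon\|f\|_2^2,\tag{4}$$
where $\alpha$ runs over $\infty$ and the representatives $D$.

On the horoballs, the negative of the depth is an invariant function $b$ with $|\nabla b|=1$ and $\operatorname{div}\nabla b=n-1$. Integration by parts gives $(n-1)\|u_\infty\|_2^2\le2\|u_\infty\|_2\|\nabla u_\infty\|_2$. Thus
$$\|\nabla u_\infty\|_2^2\ge\tfrac{(n-1)^2}4\|u_\infty\|_2^2.$$
Since every $\lambda(H_D)$ is at most $(n-1)^2/4$, (4) yields $\min_D\lambda(H_D)\le\lambda(H)+2\varepsilon$. ∎

## 6. Exact values: proof of Theorem A

We combine infinitely many subgroups, giving each a summable cost in the Poincaré series.

**Lemma 7.** *Let a residually finite group $G$ act properly by isometries on $X$. Let $K_1,K_2,\dots$ be subgroups with $\omega(K_i)<s$ and $\sup_i\omega(K_i)=s$. Suppose there are pairwise disjoint sets $Z_i\subset X\setminus\{o\}$ such that*
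$$c_i:=\sup\{(ko|x):k\in K_i,\ x\in X\setminus Z_i\}<\infty.$$
*Then $G$ has a subgroup with growth rate $s$.*

*Proof.* The series $P_{K_i}(s)$ converges. By residual finiteness, there is a finite-index subgroup $K_i'\le K_i$ whose nontrivial elements satisfy $|k|>2c_i$ and
$$\sum_{k\in K_i'\setminus\{1\}}e^{-s(|k|-2c_i)}\le2^{-i-1}.$$
For $k\in K_i'\setminus\{1\}$ and $x\notin Z_i$, we have
$$d(o,kx)=d(k^{-1}o,x)\ge d(o,x)+|k|-2c_i.$$
It follows that $(ko|kx)\ge|k|-c_i>c_i$, and hence $kx\in Z_i$.

Now let $k_j\in K'_{i_j}\setminus\{1\}$ with $i_j\ne i_{j+1}$. Applying these elements to $o$ from right to left gives
$$|k_1\cdots k_m|\ge\sum_j\big(|k_j|-2c_{i_j}\big).$$
So $L=\langle K_1',K_2',\dots\rangle$ satisfies $P_L(s)\le\sum_{m\ge0}2^{-m}<\infty$, and $\omega(L)\le s$. Since $L$ contains every $K_i'$, also $\omega(L)\ge s$. ∎

The endpoints $0$ and $\omega(G)$ lie in the spectrum. Fix $0<s<\omega(G)$.

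### Cases (b) and (c)

By Section 5, there are finitely generated undistorted subgroups $H_i$ with $\omega(H_i)<s$ and $\omega(H_i)\to s$.

Each limit set $\Lambda(H_i)$ is a proper closed subset of $\Lambda(G)$. In case (b), this holds because $H_i$ is quasiconvex of infinite index. In case (c), finitely generated undistorted subgroups of a lattice are geometrically finite [Hr]. A geometrically finite group with full limit set is a lattice, and $H_i$ is not one.

The group $G$ is non-elementary. Choose pairwise disjoint open sets $U_i\subset X\cup\partial X$ that meet $\Lambda(G)$ and miss $o$. The fixed-point pairs of loxodromic elements are dense in $\Lambda(G)^2$. So some loxodromic element has its attracting point in $U_i$ and its repelling point outside $\Lambda(H_i)$. Conjugating $H_i$ by a high power of this element gives a subgroup $K_i$ with $\Lambda(K_i)\subset U_i$.

Put $Z_i=U_i\cap X$. Suppose that $(k_jo|x_j)\to\infty$ with $k_j\in K_i$ and $x_j\notin Z_i$. After passing to subsequences, $k_jo$ and $x_j$ converge to the same boundary point. That point lies in $\Lambda(K_i)\setminus U_i$, which is empty. Thus $c_i<\infty$, and Lemma 7 applies.

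### Case (a)

*Reduction.* We may replace $G$ by a convex subgroup with the same growth rate. By passing to the essential core [CS, Proposition 3.5], we may assume that every half-space contains points arbitrarily far from its boundary. If necessary, we first subdivide $Y$, which preserves specialness and only rescales the metric.

After passing to finite index, $G$ preserves each factor of the decomposition $Y=Y_1\times\dots\times Y_q$ into irreducible complexes [CS, Proposition 2.6]. By (P), the stabilizer $G_j$ of a slice $Y_j\times\{\mathrm{pt}\}$ acts cocompactly on that slice. The metric on $Y$ is the sum of the metrics on the factors, so $\omega(G)=\max_j\omega(G_j)$. We may therefore assume that $Y$ is irreducible and essential.

In this situation $G$ contains a contracting isometry [CS, Theorem 6.3]. Since $G$ is not virtually cyclic, it fixes no point at infinity. By [CS, Proposition 5.1] and the Double Skewering Lemma of [CS], there are $g\in G$ and a half-space $\mathfrak h$ such that $g\mathfrak h\subsetneq\mathfrak h$ and no hyperplane crosses the boundaries of both $\mathfrak h$ and $g\mathfrak h$.

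Put $\mathfrak h_j=g^j\mathfrak h$ and $\mathfrak h_j^*=Y\setminus\mathfrak h_j$. Then $\bigcap_j\mathfrak h_j=\bigcap_j\mathfrak h_j^*=\emptyset$. For a nonempty convex set $C$:

**(∗)** If $C\subset\mathfrak h_j^*$, then $\pi_C(\mathfrak h_{j+1})$ is a single vertex. If $C\subset\mathfrak h_{j+1}$, then $\pi_C(\mathfrak h_j^*)$ is a single vertex.

Indeed, a hyperplane separating two such gates would split both $\mathfrak h_j^*$ and $\mathfrak h_{j+1}$. It would then cross both of their boundaries.

*Claim.* If $H$ has infinite index in $G$ and acts cocompactly on a convex set $C$, then some translate $xC$ lies in a slab $\mathfrak h_a\setminus\mathfrak h_b$.

Let $p^+$ be the gate of $\mathfrak h_1$ on $\mathfrak h_0^*$, and let $p^-$ be the gate of $\mathfrak h_0^*$ on $\mathfrak h_1$. The elements $x$ for which $xC$ contains $p^+$ or $p^-$ form finitely many cosets of $H$. Choose $x$ outside these cosets.

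Suppose that $xC$ meets every $\mathfrak h_j$. For all large $j$ it meets both $\mathfrak h_j^*$ and $\mathfrak h_{j+1}$, so by (1) and convexity it contains $g^jp^+$. The group $xHx^{-1}$ has finitely many orbits on $xC$, and $G$ acts freely. Hence $xHx^{-1}$ contains a positive power of $g$. This forces $p^+\in xC$, a contradiction.

So $xC$ misses some $\mathfrak h_b$. The same argument with $p^-$ shows that it misses some $\mathfrak h_a^*$. This proves the claim.

*Conclusion.* Proposition 5 gives convex subgroups with growth rates below $s$ and tending to $s$. Apply the claim to each, then translate by powers of $g$. We obtain conjugates $K_i$ preserving convex sets $C_i\subset\mathfrak h_{a_i}\setminus\mathfrak h_{b_i}$, such that the sets
$$Z_i=\mathfrak h_{a_i-1}\setminus\mathfrak h_{b_i+1}$$
are pairwise disjoint and miss $o$.

By (∗), the set $\pi_{C_i}(Y\setminus Z_i)$ has at most two vertices. By (1), we have $(y|x)\le d(o,\pi_{C_i}x)$ for all $y\in C_i$. The orbit $K_io$ lies within bounded distance of $C_i$, so $c_i<\infty$. Lemma 7 now completes the proof of Theorem A. ∎

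## 7. Proof of Theorem B

Cyclic groups and uniform lattices give the endpoints, so let $0<s<n-1$. We use the fact that the Hausdorff dimension of the limit set varies continuously along a continuous path of faithful convex cocompact representations; see, for example, [Bo1, Theorem 1.3].

**Step 1: a family of free products.** Apply Proposition 5 to a uniform lattice that is the fundamental group of a compact special cube complex [HW2]. We obtain a convex subgroup $\Gamma$ with $s<\omega(\Gamma)<n-1$. It is torsion-free and convex cocompact, and its limit set is not the whole sphere.

Near a point of the domain of discontinuity, choose a closed half-space $D\subset\mathbb H^n$ whose $\Gamma$-translates are pairwise disjoint and whose closure misses $\Lambda(\Gamma)$. Place $o$ on the hyperplane bounding $D$. As in Section 6,
$$c_0=\sup\{(\gamma o|x):\gamma\in\Gamma,\ x\in D\}<\infty.$$
Consequently,
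$$d(o,\gamma x)\ge d(o,x)+|\gamma|-2c_0\qquad(x\in D,\ \gamma\in\Gamma).\tag{5}$$

Consider the ray from $o$ that enters $D$ perpendicularly. For $t>0$, let $\sigma_t$ be the reflection in the hyperplane orthogonal to this ray at distance $t$ from $o$.

If $x\notin\operatorname{int}D$, then $\sigma_tx\in D$. If also $x\neq o$, the angle at $o$ between $x$ and $\sigma_to$ is at least $\pi/2$. The law of cosines gives $\cosh d(\sigma_to,x)\ge\cosh(2t)\cosh d(o,x)$. Therefore
$$d(o,\sigma_tx)\ge d(o,x)+2t-\log4\qquad(x\notin\operatorname{int}D).\tag{6}$$

Let $w\mapsto w_t$ be the representation of $\Gamma*\langle\sigma\mid\sigma^2\rangle$ that is the identity on $\Gamma$ and sends $\sigma$ to $\sigma_t$. Put $t_0=2c_0+\log4>1$. Consider a reduced word $w=\gamma_0\sigma\gamma_1\cdots\sigma\gamma_m$, meaning that $\gamma_1,\dots,\gamma_{m-1}\ne1$. Starting at $\gamma_mo$ and applying (6) and (5) alternately, we get
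$$|w_t|\ge\sum_{j=0}^m|\gamma_j|+m(2t-t_0).\tag{7}$$
In particular, the representation is faithful for $t\ge t_0$.

**Step 2: choosing a subgroup.** Fix $c>0$ such that geodesics between points of $\Gamma o$ stay within distance $c$ of $\Gamma o$. Set
$$\kappa=\frac1{3c}\log\big(1+e^{-2s(c+t_0)}\big)>0.$$
By Proposition 5 applied to $\Gamma$, there is a convex cocompact subgroup $H\le\Gamma$ with
$$\max\{0,s-\kappa\}<\omega(H)<s.$$

Consider all $x\in\Gamma$ such that $xo$ is within distance $c$ of a geodesic $[o,ho]$ with $h\in H$. Since $Ho$ is quasiconvex, these elements lie in finitely many cosets $Hf$. Let $F$ be a set of representatives of these cosets, and let $M=\max_{f\in F}|f|$. Define
$$L=\langle H,\ f\sigma f^{-1}:f\in F\rangle,$$
and let $L_t$ be its image under $w\mapsto w_t$.

**Step 3: upper bound for large $t$.** Write $w\in L$ as
$$w=h_0(f_1\sigma f_1^{-1})h_1\cdots(f_m\sigma f_m^{-1})h_m,$$
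with $h_j\in H$, $f_j\in F$ and $m$ minimal.

The interior syllables $\gamma_j=f_j^{-1}h_jf_{j+1}$ are nontrivial. Otherwise we would have $f_j=f_{j+1}$ and $h_j=1$, contradicting minimality. So (7) applies, and $\sum|\gamma_j|\ge\sum|h_j|-2Mm$.

For $t\ge t_0$, it follows that $m\le|w_t|$ and $\sum|h_j|\le(1+2M)|w_t|$. Since $H$ is convex cocompact, the word length of $w$ in $L$ is bounded by an affine function of $|w_t|$. Thus $L_t$ is convex cocompact for every $t\ge t_0$.

The same estimates give
$$P_{L_t}(s)\le P_H(s)\sum_{m\ge0}\Big(\#F\cdot P_H(s)\,e^{s(t_0+2M)}\,e^{-2st}\Big)^m.$$
This is finite for large $t$, and then $\omega(L_t)\le s$.

**Step 4: lower bound at $t_0$.** Let $h\in H$ and $k=\lfloor|h|/(3c)\rfloor$. For $1\le j\le k$, choose $x_j\in\Gamma$ such that $x_jo$ is within $c$ of the point of $[o,ho]$ at distance $3cj$ from $o$. The elements $x_j$ are distinct and lie in $HF$.

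For each subset $J=\{j_1<\dots<j_q\}$ of $\{1,\dots,k\}$, put
$$w(h,J)=(x_{j_1}\sigma x_{j_1}^{-1})\cdots(x_{j_q}\sigma x_{j_q}^{-1})\,h\in L.$$
By uniqueness of reduced words, distinct pairs $(h,J)$ give distinct elements. By the triangle inequality,
$$|w(h,J)_{t_0}|\le|h|+2q(c+t_0).$$
Summing over $J$ and $h$ gives
$$P_{L_{t_0}}(s)\ge\sum_{h\in H}e^{-s|h|}\big(1+e^{-2s(c+t_0)}\big)^{\lfloor|h|/(3c)\rfloor}\ge\tfrac12P_H(s-\kappa)=\infty.$$
Hence $\omega(L_{t_0})\ge s$.

By continuity, $\omega(L_t)=s$ for some $t\ge t_0$. Selberg's lemma provides a torsion-free, orientation-preserving subgroup of finite index in $L_t$. This subgroup has the same limit set. ∎

## 8. Proof of Theorem C

Let $M$ be a closed quaternionic hyperbolic manifold of quaternionic dimension $2$. In the standard normalization, $\pi_1M$ has growth rate $10$, and every subgroup of infinite index has growth rate at most $8$ [Co].

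Fix $0.9<\omega_1<\dots<\omega_m<1$. Let $M_i$ be a copy of $M$, rescaled so that $K_i=\pi_1M_i$ has growth rate $\omega_i$. Every subgroup of $K_i$ then has growth rate equal to $\omega_i$ or at most $0.8$.

Take a vertex with a loop $\tau$ of length $a$, and join the vertex to each $M_i$ by an edge of length $a$. The universal cover $X$ of this space is CAT($-\kappa$) for some $\kappa>0$. The group
$$\widehat G=K_1*\dots*K_m*\langle\tau\rangle$$
acts properly and cocompactly on $X$.

With $o$ a lift of the vertex, lengths add along reduced words. Fix $a$ so large that the sum of $e^{-|k|}$ over the nontrivial elements of the free factors is less than $1$. Then $\omega(\widehat G)\le1$. In what follows, $\omega^*$ and $\rho_r$ refer to the ambient group $\widehat G$.

Fix $\varepsilon>0$ smaller than $0.1$ and than every difference $\omega_{i+1}-\omega_i$. Choose $r$ so that the error in Proposition 1 is at most $\varepsilon/3$. Then choose an integer $q$ such that $R=qa/3$ satisfies $R>2r$ and $1-2r^2/R^2\ge e^{-r\varepsilon/3}$. Put
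$$G=\langle\tau^{iq}K_i\tau^{-iq}:1\le i\le m\rangle\cong K_1*\dots*K_m.$$
This group is torsion-free and hyperbolic. As a nontrivial free product, it does not have property (T).

The quotient $G\backslash X$ has a compact, locally convex core. The core consists of a segment with the manifolds $M_i$ attached by edges at spacing $qa$. Its universal cover is a closed convex set $C\subset X$, on which $G$ acts properly and cocompactly.

Cut $C$ at the lifts of the $m-1$ midpoints between consecutive attaching points, and assign each cut point to the side of lower index. Distinct cut points are at least $qa$ apart. We therefore get a $G$-invariant, $R$-sparse partition $\mathcal V$. The stabilizer in $G$ of each part is conjugate in $\widehat G$ to some $K_i$.

Let $H\le G$ be arbitrary. For $x\in\widehat G$, let $\phi(x)$ be the nearest point of $C$ to $xo$. Lemma 3 with $\ell=r$, together with Proposition 1, gives
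$$\sup_{D\in\mathcal V}\omega^*(H_D)\le\omega^*(H)\le\sup_{D\in\mathcal V}\omega^*(H_D)+\varepsilon.$$
Since $\omega(\widehat G)/2\le0.5$, the supremum is either at most $0.8$ or equal to some $\omega_i$. Consequently,
$$\{0,\omega_1,\dots,\omega_m\}\subset\operatorname{Spec}(G,C)\subset[0,\,0.8+\varepsilon]\cup\bigcup_{i=1}^m[\omega_i,\,\omega_i+\varepsilon].$$
The intervals on the right are pairwise disjoint, so there is a gap immediately below each $\omega_i$. ∎
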